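\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Perturbations of exponential maps:\\ Almost every map is hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the exponential map $\lambda e^z$ has an attracting cycle for Lebesgue almost every $\lambda$. This confirms a conjecture attributed to Hubbard. In particular, the bifurcation locus of the exponential family has zero area.
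\end{abstract}

\section{Introduction and main results}

This paper concerns the typical behaviour of the maps
$$z\mapsto\lambda e^z,\qquad\lambda\in\C\setminus\{0\}.$$
Each of them has a single singular value, the omitted value $0$. A parameter is \emph{hyperbolic} if the map has an attracting cycle. The hyperbolic components have been described in detail by Baker and Rippon \cite{BR}, Eremenko and Lyubich \cite{EL}, and Rempe and Schleicher \cite{RS}. Much less was known about the size of their complement. Qiu \cite{Q} showed that it has Hausdorff dimension two, and Hubbard suggested that it nevertheless has zero area; see \cite{Q} and \cite[Section 1]{D}. We prove that this is the case.

\begin{theorem}\label{main}
The set of non-hyperbolic parameters in the exponential family has Lebesgue measure zero.
\end{theorem}

Let us compare this with earlier work.

\begin{remark}~
\begin{itemize}
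\item Bade\'nska \cite{B} proved that the non-hyperbolic parameters with a bounded, non-recurrent singular orbit form a null set. Aspenberg and Cui \cite{AC}, whose paper is our starting point, removed the boundedness assumption. Both proofs rest on uniform expansion along the singular orbit. Theorem \ref{main} makes no assumption on recurrence, expansion or combinatorics.
\item Wang and Zhang \cite{WZ} showed that $\lambda=1$ is a density point of hyperbolic parameters, and Dobbs \cite{D} showed the same for every Misiurewicz parameter. These statements about individual parameters do not follow from Theorem \ref{main}.
\item Avila, Lyubich and Shen \cite{ALS} proved that almost every polynomial $z^d+c$ is hyperbolic or infinitely renormalizable. Theorem \ref{main} has no such exception, and its proof uses neither puzzles nor renormalization.
\end{itemize}
\end{remark}

The \emph{bifurcation locus} is the set of parameters near which the iterates of $0$ do not form a normal family. Whether it has zero area is stated as an open problem in \cite{AC}, and density of hyperbolicity is discussed in \cite{RS,AC}. Both questions are answered by the following immediate consequence of Theorem \ref{main}.

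\begin{theorem}
The bifurcation locus of the exponential family has zero area, and hyperbolic maps are dense in this family.
\end{theorem}

The proof compares two lengths: the radius $u_n$ of the largest disk about $0$ on which the $n$-th iterate is injective, and the distance $d_n$ from $0$ to its first $n$ images. We say that the map has \emph{bounded geometry} if $\inf u_{n+1}/d_n>0$. Sections \ref{s3} and \ref{s4} show that almost every non-hyperbolic map has bounded geometry. Section \ref{s5} shows that almost no such map has almost indifferent cycles. For the remaining maps we prove in Section \ref{s6} that the push-forward of quadratic differentials contracts at a definite rate. It follows that they lie in a countable union of porous sets.

\begin{remark}
Several ideas are taken from elsewhere. The contraction of the push-forward is due to Thurston \cite{DH}, and was applied to exponential maps by Urba\'nski and Zdunik \cite{UZ}. Differentials with double poles along a cycle come from Epstein \cite{E} and Levin \cite{L}. Lemma \ref{mult} is a version of Levin's multiplier inequality with constants independent of the period. We create attracting cycles by sending the singular orbit far to the right and then far to the left, as in \cite{WZ,D,AC}. The absence of attracting cycles is used to control pullbacks as in \cite{LPS}. The count in Lemma \ref{crowd} is in the spirit of Benjamini and Schramm \cite{BS}. For another recent use of the hyperbolic area of a punctured plane in dynamics, see Ye \cite{Y}.
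\end{remark}

\section{Preliminaries}

We use the parameter $\kappa=\log\lambda$ and write $f(z)=f_\kappa(z)=e^{z+\kappa}$. The disk with centre $a$ and radius $r$ is $D(a,r)$, and $kB$ is the disk concentric with $B$ and $k$ times as large. The letters $c,C$ denote positive constants which may change from line to line, and $a\sim b$ means $cb\le a\le Cb$. When a parameter has been fixed, constants may depend on it.

\subsection{Inverse branches}

Put
$$\xi_n=f^n(0),\quad \Delta_n=Df^n(0)=\xi_1\cdots\xi_n,\quad P_n=\{\xi_0,\dots,\xi_n\},\quad d_n=\min_{1\le j\le n}|\xi_j|.$$
Branches of $f^{-n}$ continue along all paths avoiding $P_{n-1}$. In particular they are defined on the left half-plane $H_n=\{|f|<d_n\}$. The \emph{depth} of a point of $H_n$ is its distance to $\partial H_n$. Any single-valued branch $h$ of $f^{-n}$ is univalent, and so are its \emph{partial branches} $f^{n-i}\circ h$, $0\le i\le n$.

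Let $\psi_n$ be the branch of $f^{-n}$ with $\psi_n(\xi_n)=0$. Let $\theta_n$ be the radius of the largest disk about $\xi_n$ to which it extends, so $\theta_0=\infty$. Since $f$ is injective on a disk exactly when its radius is at most $\pi$, Koebe's theorem gives
\begin{equation}\label{radii}
\theta_n\sim|\Delta_n|u_n,\qquad u_{n+1}\sim\min\{\theta_n,1\}/|\Delta_n|.
\end{equation}
If $f$ is not hyperbolic, then
\begin{equation}\label{nonhyp}
u_n\le 18d_n.
\end{equation}
Indeed, choose $j\le n$ with $|\xi_j|=d_n$. Then $f^j$ is univalent and omits $0$ on $D(0,u_n)$, so it maps $D(0,u_n/2)$ into $D(0,9d_n)$.

\begin{lemma}\label{obst}
Let $1\le p\le n$, and let $D(\xi_n,r)$ be the largest disk about $\xi_n$ on which the branch of $f^{-p}$ sending $\xi_n$ to $\xi_{n-p}$ is defined. Then there is $0\le j<p$ with $|\xi_n-\xi_j|=r$ and
$$|\xi_{n-j}|\le\frac{\Lambda r}{|\Delta_j|},\qquad \frac1\Lambda\le\frac{|\Delta_n|}{|\Delta_j\Delta_{n-j}|}\le\Lambda,\qquad\text{where }\Lambda=C\Big(1+\frac r{\theta_j}\Big)^C.$$
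\end{lemma}

\begin{proof}
The branch is obtained by taking successive logarithms. So some partial branch $\phi$ of length $j<p$ extends to a larger disk and vanishes at a point of $\partial D(\xi_n,r)$. This point is $\xi_j$, and $\phi=\psi_j$ near it. Hence $\phi$ is univalent on $D(\xi_n,r)\cup D(\xi_j,\theta_j)$. Apply Koebe's theorem along a chain of $C+C\log^+(r/\theta_j)$ disks from $\xi_j$ to $\xi_n$.
\end{proof}

\subsection{Quadratic differentials}

For $E\subset\C$, let $Q(E)$ be the space of rational functions $q=O(z^{-3})$ whose poles are simple and lie in $E$. We regard them as quadratic differentials, with norm $\|q\|=\int_\C|q|$. The push-forward is $f_*q(w)=w^{-2}\sum_{f(z)=w}q(z)$. Densities such as $|q|$ are pushed forward in the same way, and $|f_*q|\le f_*|q|$. Summing the series gives
\begin{equation}\label{push}
f_*\sum_x\frac{a_x}{z-x}=\sum_x\frac{a_x}{w(w-f(x))}\quad\text{if }\sum a_x=0,\qquad f_*\frac1{(z-x)^2}=\frac{f(x)}{w(w-f(x))^2}.
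\end{equation}
Thus $f_*$ maps $Q(E)$ to $Q(f(E)\cup\{0\})$. We have $\|f_*q\|<\|q\|$ for $q\ne0$, since otherwise $q(z+2\pi i)/q(z)$ would be a positive constant.

For a function $v$ on $E$ put $\langle v,q\rangle=\sum_xv(x)\Res_xq$. This functional vanishes on $Q(E)$ exactly when $v$ is affine. A \emph{quasiconformal vector field} is a continuous function $V$ with $V(0)=0$, $V=O(|z|\log|z|)$ at $\infty$, and $\|V\|:=\|\bar\partial V\|_\infty<\infty$. Then $\langle V,q\rangle=-\frac1\pi\int q\,\bar\partial V$. By the Hahn--Banach theorem, a functional of norm $N$ on a subspace of $Q(\C)$ is given by such a field with $\|V\|\le\pi N$. The usual modulus of continuity of $V$ shows that the $2\pi i$-periodic function $W=(V\circ f)/f$ satisfies
\begin{equation}\label{zyg}
|W(z)-W(z')|\le C\|V\|\min\Big\{|z-z'|\Big(1+\log^+\frac1{|z-z'|}\Big),\ 1+|\re(z-z')|\Big\}.
\end{equation}
A locally bounded, measurable family $V_t$ of such fields generates a unique flow, which is $\exp(2\int\|V_t\|\,dt)$-quasiconformal. See \cite{R}; the measurable case follows by averaging in time.

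\subsection{Regular parameters}

Let $\mathcal N$ be the closed set of non-hyperbolic parameters.

\begin{definition}
A parameter $\kappa_0\in\mathcal N$ is \emph{regular} if all its cycles are repelling, it is a Lebesgue density point of $\mathcal N$, and
\begin{equation}\label{marc}
\int_{D(\kappa_0,1)}\frac{\dist(\kappa,\mathcal N)}{|\kappa-\kappa_0|^3}<\infty.
\end{equation}
\end{definition}

Almost every point of $\mathcal N$ is regular. Indeed, parameters with an indifferent cycle lie on boundaries of hyperbolic components, which are piecewise analytic \cite{EL,RS}. And \eqref{marc} holds at almost every point of any closed set, by Marcinkiewicz's theorem \cite[Chapter I, \S2.3]{St}.

For a regular parameter the Julia set is $\C$ and escaping points are dense \cite{BR,EL}. In particular $u_n\to0$.

\section{Phase-parameter relation}\label{s3}

In this section we show that the singular orbit can be moved freely by the parameter as soon as $|\Delta_n|d_n$ is large. No other expansion is assumed.

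\subsection{Transversality}

\begin{definition}
The map $f$ has a \emph{gap of width $S$ at radius $d$} if, with $\delta=e^{-S}d$, there are $y_1,y_2\in D(0,\delta)$ with $|y_1-y_2|>e^{-\sqrt S}\delta$ such that each $y_i$ enters $D(0,e^{-S}\delta)$ at some positive time and lies outside $\overline{D(0,d)}$ at all earlier positive times.
\end{definition}

This is an open condition on $\kappa$.

\begin{lemma}\label{green}
There are absolute constants $S_0,C$ such that if $f$ has a gap of width $S\ge S_0$ at radius $d$, then
$$d\,|\Res_0q|\le C\|q-f_*q\|\qquad\text{for all }q\in Q(\{0\}\cup\{|z|\ge d\}).$$
\end{lemma}

\begin{proof}
We choose constants $1\ll s\ll T\ll S_0$, and use the coordinate $\omega=\log(z/d)+T$ on the cylinder $\C/2\pi i\mathbb Z$.

\emph{An expanding metric.} Let $Z$ consist of the orbits of $y_1,y_2$ from time one up to and including their entry into $D(0,e^{-S}\delta)$. Let $\rho$ be the hyperbolic density of $\C\setminus(Z\cup\{0\})$. Then $f^*\rho$ is that of $\C\setminus f^{-1}(Z)$. On the circle $|z|=2\delta$ we have $\rho\le C/(\delta S)$, by comparison with an annulus. We also have $f^*\rho\ge c/(\delta\sqrt S)$ there, by comparison with $\C\setminus\{y_1,y_2\}$. The points of $Z$ outside this circle belong to $f^{-1}(Z)$. Apply the Ahlfors--Schwarz lemma to the metric which equals $\max\{\rho,f^*\rho\}$ outside the circle and $f^*\rho$ inside. It gives
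$$f^*\rho\ge\rho\quad\text{on }\{|z|\ge2\delta\}.$$
On the band $|\re\omega|<T/2$, the metric $\rho$ is comparable to a constant multiple of $|d\omega|$; see \cite{BP}.

Suppose that $x$ and $f^k(x)$, $k\ge1$, lie in $\{|\re\omega|<T/4\}$, and that the orbit between them stays in $\{\re\omega>-T/4\}$. Pull back an $\omega$-segment of length $\ell\le cT$ starting at $f^k(x)$. By induction its pullbacks have no larger $\rho$-length, and so cannot reach $\re\omega=-T/2$. Within the band they have length at most $C\ell$. Hence the inverse branch $\phi$ along the orbit is univalent on the disk of radius $cT$ in the $\omega$-plane. Its image embeds in the cylinder, so
\begin{equation}\label{contr}
|\phi'|\le C/T\quad\text{at the centre of this disk.}
\end{equation}

\emph{A disk carrying mass.} Let $F=z^2q$ and $M=\max_{\re\omega=0}|F|$, so that $M\ge e^{-T}d\,|\Res_0q|$. Let $\nu$ be the measure with density $|q|$, and let $\mathcal D=\{\re\omega<-s\}$. By the Schwarz lemma $\nu(\mathcal D)\le Ce^{-s}M$. Maximize $|F|(1-\re\omega)^2$ over $\re\omega\le1$. By the same lemma the maximum is attained at some $\omega_0$ with $\re\omega_0\ge-1$. Put $B=D(\omega_0,r)$ with $r=c(1-\re\omega_0)$. Cauchy's estimate gives $|F|\ge cM/r^2$ on $2B$.

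Let $G$ be the set of points of $2B$ which visit $2B$ at most twice, counting time zero, as long as they have not entered $\mathcal D$. We claim that $G$ has $\omega$-area at least $cr^2$.

Let $x\in B\setminus G$. Its first return to $4B$, at time $k$, occurs before it enters $\mathcal D$. Let $\phi$ be the corresponding branch, and $\gamma$ the modulus of its derivative at the centre.

Suppose first that $\gamma s>r/10$. Then $f^k$ is almost affine on $B$, and the points of $B$ which it maps to $4B$ have area at most $Cs\gamma^2r^2$. By \eqref{contr}, $\gamma\le C/T$, and the values of $\gamma$ for two different such $k$ differ by a factor at least $cT$. So all points $x$ of this kind have total area at most $Csr^2/T^2$.

Suppose now that $\gamma s\le r/10$. Let $U$ be the image under $\phi$ of the disk of radius $s$ centred $3s$ to the left of $f^k(x)$. Then $U\subset D(x,5\gamma s)\subset2B$ and $f^k(U)\subset\mathcal D$. If $f^i(U)$ meets $2B$ for some $0<i<k$, it has diameter at least $cr$, because $f^i(x)\notin4B$. By \eqref{contr} the diameters of successive such images grow by a factor at least $cT$. Apart from the first of these times, therefore, only a proportion $C/T^2$ of $U$ is ever in $2B$. So $G$ has definite density in $D(x,5\gamma s)$. Vitali's covering lemma now proves the claim.

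\emph{Conclusion.} Let $a(x)\le2$ be the number of visits of $x$ to $G$ before it enters $\mathcal D$. Then $a-a\circ f$ equals $1_G$ outside $\mathcal D$, and is at least $-2$ on $\mathcal D$. Since $|q|\le f_*|q|+|q-f_*q|$, we get
$$cM-Ce^{-s}M\le\nu(G)-2\nu(\mathcal D)\le\int(a-a\circ f)\,d\nu\le2\|q-f_*q\|.$$
The constants on the left do not depend on $s$, so the lemma follows.
\end{proof}

\begin{lemma}[Transversality]\label{trans}
Under the same assumption there are $\dot\kappa\in\C$ and a quasiconformal vector field $V$ with $\|V\|\le C/d$ such that $\widetilde V=(V\circ f)/f-\dot\kappa$ equals $V$ on $\{|z|\ge d\}$ and $\widetilde V(0)=-1$. If $d\le d_n$, then
\begin{equation}\label{pp}
\dot\kappa\,\xi_j'(\kappa)=\Delta_j+\widetilde V(\xi_j),\qquad0\le j\le n.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{green} there is $V$ with $\|V\|\le C/d$ and $\langle V,q-f_*q\rangle=\Res_0q$ for all $q$ considered there. By \eqref{push}, the function $V-(V\circ f)/f-1_{\{0\}}$ is affine on $\{0\}\cup\{|z|\ge d\}$. After subtracting a linear function from $V$, it is a constant $-\dot\kappa$. Formula \eqref{pp} follows by induction from $\xi_{j+1}'=\xi_{j+1}(\xi_j'+1)$.
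\end{proof}

\subsection{Capturing the singular orbit}

Fix $\kappa_0$ and $K\ge1$. Let $d=\min\{d_n,1\}$ or any smaller positive number, and put $S=\log(|\Delta_n|d)$. Let $1/K\le\ell\le S$ and $S^{-3}\le r\le\ell/4$. Take a segment of length at most $K\ell$ starting at $\xi_n$, possibly a single point, and let $\Omega_a$ be its $a\ell$-neighbourhood. We call $\zeta\in\Omega_1$ a \emph{trap of order $k\ge0$} if
$$f^j(D(\zeta,r))\cap D(0,d)=\emptyset\quad(1\le j\le k),\qquad f^{k+1}(D(\zeta,r))\subset D(0,e^{-3S}d).$$

\begin{lemma}\label{capture}
There is $c_0=c_0(K,\kappa_0)>0$ with the following property. Suppose that $S\ge1/c_0$, that $\psi_n$ extends to $\Omega_2$, that a trap exists, and that one of the following holds:
\begin{itemize}
\item[(a)] $\ell\,(\ell+1+|\re\xi_n|)\,e^{-S}\le c_0r$;
\item[(b)] $r\ge1/c_0$, and $|\re(\xi_n-\xi_i)|\le2S$ for some $i<n$.
\end{itemize}
Then there is a univalent map $\varkappa:\Omega_1\to D(\kappa_0,e^{-S/2})$ with $\varkappa(\xi_n)=\kappa_0$ which sends every trap of order $k$ to a parameter with an attracting cycle of period $n+k+1$.
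\end{lemma}

\begin{proof}
Put $i=0$ in case (a), and let $\chi(\kappa)=\xi_n(\kappa)-\xi_i(\kappa)+\xi_i(\kappa_0)$. The map $\varkappa$ will be an inverse branch of $\chi$.

For $1\le j\le n$ the map $f^j\circ\psi_n$ is univalent and omits $0$ on $\Omega_2$. By Koebe's theorem, on $\Omega_{3/2}$ we have
\begin{equation}\label{koe}
|f^j\circ\psi_n|\ge d_*:=cd,\qquad|(f^{j-1}\circ\psi_n)'|\le C/\ell,\qquad|\psi_n'|\sim e^{-S}d,
\end{equation}
where we may take $c<1/2$. Given $\zeta\in\Omega_1$, let $\zeta_t=\xi_n+t(\zeta-\xi_n)$. For $0\le t\le1$ we shall construct a path $\kappa_t$ with $\chi(\kappa_t)=\zeta_t$, and isotopies $h_t,\tilde h_t$ starting at the identity, such that
\begin{equation}\label{iso}
f_{\kappa_t}\circ\tilde h_t=h_t\circ f,\qquad h_t=\tilde h_t\ \text{ on }\{|z|\ge d_*\},\qquad x_t:=\tilde h_t^{-1}(0)\in\psi_n(\Omega_{5/4}).
\end{equation}
The maps will be $(1+\eps)$-quasiconformal with $\eps=C_1\ell e^{-S}$, where $C_1$ is a large constant.

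Suppose that this has been done up to time $t$. Then $\xi_j(\kappa_t)=\tilde h_t(f^j(x_t))$ for $j\le n$. The map $\tilde h_t$ commutes with translation by $2\pi i$, so it changes a difference $z-z'$ by at most $C\eps(1+|\re(z-z')|)$. Apply this to the equation $\chi(\kappa_t)=\zeta_t$. Using \eqref{koe} and (a) or (b), we get
\begin{equation}\label{track}
|f^n(x_t)-\zeta_t|\le r/2.
\end{equation}
Thus the last condition in \eqref{iso} holds with room to spare.

Since $\eps S$ is small, $h_t$ and $\tilde h_t$ multiply all distances in $D(0,d)$ which exceed $e^{-4S}d$ by almost the same factor $a_t$, and $a_td\le2$. Let $\zeta^*$ be a trap. The points $\tilde h_t(\psi_n(\zeta^*\pm r/2))$ show that $f_{\kappa_t}$ has a gap of width $S-O(\log S)$ at radius $a_td_*/2$. This radius is less than $d_n(\kappa_t)$. Koebe's theorem for the branch $\tilde h_t\circ\psi_n\circ h_t^{-1}$ gives
$$|\Delta_n(\kappa_t)|\sim e^S/(a_td),\qquad|\Delta_i(\kappa_t)|\le|\Delta_n(\kappa_t)|/2.$$
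So \eqref{pp}, \eqref{zyg} and (a) or (b) yield $|\dot\kappa\,\chi'(\kappa_t)|\ge ce^S/(a_td)$.

In particular $\chi'(\kappa_t)\ne0$, and the path $\kappa_t$ continues. Multiply $V,\widetilde V,\dot\kappa$ by a scalar so that $\dot\kappa=d\kappa_t/dt$. Then $\|V\|\le C\ell e^{-S}$, with $C$ independent of $C_1$. The relation $V(2)=V(2+2\pi i)$ controls the linear part of $V$. Hence $V$ is locally bounded and $|\dot\kappa|\le C\ell e^{-S}$. All this persists for a short time. The admissible fields form a compact set with closed graph in $t$, so they can be chosen measurably in $t$. We continue $h_t$ and $\tilde h_t$ by the flows of $V$ and $\widetilde V$, which preserves \eqref{iso}. The bounds are uniform, so the construction converges at the end of any time interval and reaches $t=1$.

We obtain an inverse branch $\varkappa$ of $\chi$ on the convex set $\Omega_1$. Suppose that $\zeta$ is a trap of order $k$. By \eqref{track}, the domain $\tilde h_1(\psi_n(D(\zeta,r)))$ contains $D(0,cre^{-S}a_1d)$. Its first $n+k$ images under $f_{\kappa_1}$ avoid $D(0,a_1d_*/2)$, and the next one lies in $D(0,2e^{-3S}a_1d)$. This gives the attracting cycle.
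\end{proof}

\section{Unbounded geometry is rare}\label{s4}

\begin{proposition}\label{prop4}
Every regular parameter has bounded geometry.
\end{proposition}

Throughout this section $\kappa_0$ is regular and $\inf u_{n+1}/d_n=0$. We derive a contradiction. Put
$$U_n=\log\frac1{u_n},\qquad R_n=\log^+\frac1{d_n},\qquad M_n=\log|\Delta_n|,\qquad T_n=|\xi_{n+1}|.$$

\begin{lemma}\label{slow}
$R_n=o(U_n)$.
\end{lemma}

\begin{proof}
We may assume that $d_n\to0$. Put $L_n=M_n-R_n$. Call $n$ a \emph{record} if $t_n=R_{n+1}-R_n>0$. Then $\xi_n$ has depth $t_n$ in $H_n$, so $t_n\le\theta_n$. If $\theta_n\ge1$, then \eqref{radii} and \eqref{nonhyp} give
\begin{equation}\label{Lt}
L_n-t_n=U_{n+1}-R_{n+1}+O(1)\ge-C.
\end{equation}
We first show that
\begin{equation}\label{room}
\theta_n=o(L_n)\quad\text{along any sequence of records with }L_n\to\infty.
\end{equation}
Suppose instead that $\theta_n\ge L_n/K$. Apply Lemma \ref{capture} with $d=d_n$, $\ell=L_n/2K$, $r=\ell/4$ and the segment $[\xi_n-5L_n,\xi_n]$. The branch $\psi_n$ extends to $\Omega_2\subset H_n\cup D(\xi_n,\theta_n)$. Condition (b) holds with $|\xi_{i+1}|=d_n$, by \eqref{Lt}. All points within $\ell/2$ of the left end of the segment are traps. By Koebe's theorem, hyperbolic parameters have definite density in arbitrarily small disks about $\kappa_0$. This is impossible, and \eqref{room} follows.

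Next, $U_n-R_n$ is unbounded. Otherwise $t_n$ would be unbounded, and \eqref{Lt} and \eqref{room} would give a contradiction.

Fix $K\ge2$, and take $n_0$ with $S_0=U_{n_0}-R_{n_0}$ large. Let $n\ge n_0$ be minimal with $R_{n+1}>R_{n_0}+S_0/K$. For $n_0\le i\le n$, let $j$ be the index given by Lemma \ref{obst} for $\psi_i$. If $j\ge n_0$, then $\theta_j\le\theta_i/2$, since otherwise $|\xi_{i-j}|\le Cu_j<d_n$. Starting from $n$ and repeating, we reach an index $j<n_0$ with $|\xi_n-\xi_j|\le2\theta_n$. Hence
$$R_{n+1}-R_{n_0}\le2\theta_n.$$
So $\theta_n\ge1$, and $L_n\ge S_0/2-C$ by \eqref{radii}. Put $n_1=n+1$. By \eqref{Lt} and \eqref{room},
$$S_1:=U_{n_1}-R_{n_1}\ge L_n/2\ge3K(R_{n_1}-R_{n_0})\ge3S_0.$$
Iterating, we get $n_k$ and $S_k$ such that $R_j\le R_{n_0}+2S_k/K$ and $U_j\ge S_k$ for $n_k\le j<n_{k+1}$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

We draw some consequences. Let $j$ be the index of Lemma \ref{obst} for $\psi_n$. If $j=0$, then $\theta_n\ge d_n$. Otherwise $\theta_n\ge\theta_j\min\{1,cd_n/u_j\}$. Since $u_j/d_j\to0$, induction gives $\theta_n\ge cd_n$. By \eqref{radii} and Lemma \ref{slow}, therefore,
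\begin{equation}\label{MR}
M_n\to\infty,\qquad R_{n+1}=o(M_n).
\end{equation}
If $\theta_n\le20$, then $\log\Lambda\le M_j/2+C$ in Lemma \ref{obst}, and so
\begin{equation}\label{back}
\log\frac1{|\xi_{n-j}|}\ge\log\frac1{\theta_n}+\frac{M_j}2-C,\qquad M_n\le M_{n-j}+2M_j+C.
\end{equation}

\begin{lemma}\label{small}
$T_n\le M_n^{1/100}$ for all large $n$.
\end{lemma}

\begin{proof}
Call $n$ \emph{bad} if the inequality fails, and suppose that infinitely many $n$ are bad. Let $n$ be large and bad, with $\theta_n<20$. Then $T_j\ge e^{-20}T_n$, and $M_j\le2R_n+C=o(M_n)$ by \eqref{back}. So $j$ is bad and $T_jM_j^{-1/200}\ge T_nM_n^{-1/200}$. The last quantity is large, so all indices remain large when we repeat this step. Hence there are arbitrarily large bad $n$ with $\theta_n\ge20$.

For these we apply Lemma \ref{capture} with $d=e^{-R_n}$, $\ell=10$ and the segment $\{\xi_n\}$. Here $S\sim M_n$. Consider points $\zeta\in D(\xi_n,5)$.

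If $T_n\ge S^2$, take $r=1/10$. Every $\zeta$ with $|\arg f(\zeta)-\pi|<1$ is a trap of order one. Condition (a) holds because $|\xi_n|e^{-S}=e^{R_n-M_{n-1}}\to0$.

If $T_n<S^2$, take $r=S^{-3}$. Every $\zeta$ with $|\arg f(\zeta)|<1$ and $|\arg f^2(\zeta)-\pi|<1$ is a trap of order two. Condition (a) holds because $|\re\xi_n|\le C\log S$.

In both cases the traps have definite area. By Koebe's theorem, $\kappa_0$ is not a density point of $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
Fix a small $\eps_0>0$, and call $n$ \emph{good} if $T_n\ge1$ and $\theta_n\ge\eps_0$.

Suppose that $T_n\ge1$ and $\theta_n<\eps_0$. With $j$ as above, put $n'=n-j-2$. By \eqref{back}, $\xi_{n-j}$ is very small, so $n'\ge0$, and
$$T_{n'}=|\xi_{n-j-1}|\ge\log(1/\eps_0)+M_j/2-C.$$
Lemma \ref{small} gives $T_n\le2T_j\le M_j/4+C$, so $T_{n'}\ge2T_n$. The second inequality in \eqref{back} gives $M_{n'}\ge M_n-CT_{n'}$.

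For large $y$, start from the first $n$ with $M_{n+1}>y$. It satisfies $T_n>1$. Repeat the step $n\mapsto n'$ until a good time is reached. The values of $T$ at least double at each step and never exceed $y^{1/100}$. So the good time has $M\in[y-Cy^{1/100},y]$. Consequently, for large $x$ there are at least $cx^{0.99}$ good times with $M_n\in[x/2,x]$.

Let $n$ be one of them. We claim that $D(\xi_n,\eps_0/4)$ contains a disk of radius $2x^{-1/10}$ which is mapped into $\{\re z<-cx^2\}$ in at most $\log x$ steps, while staying a definite distance from $0$.

Let $T_*$ be a large constant. Escaping points are dense, and derivatives along their orbits tend to infinity. By compactness modulo $2\pi i$ if $T_n$ is bounded, and directly otherwise, it suffices to treat the following situation: we have a disk $D(a,10)$ with $T=|f(a)|\ge T_*$, which is the image of a part of $D(\xi_n,\eps_0/4)$ with bounded distortion and derivative at most $CT_n$. In the second case this disk is chosen inside the image of $D(\xi_n,\eps_0/4)$. To make sure that such a choice is possible, we sharpen the notion of a good time by requiring $\theta_n\ge20$ when $T_n\ge T_*$, and we then work in $D(\xi_n,9)$ instead, with $a=\xi_n$. The descent above is unaffected: if $T_n\ge T_*$ and $\theta_n<20$, then $T_j\ge e^{-20}T_n$ is large, and Lemma \ref{small} gives $T_{n'}\ge M_j/2-C\ge2T_n$. So in all cases $T_*\le T\le x^{1/100}$.

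The disks of radius $10$ about the real points $e^{\pm3}T$ have univalent pullbacks in $D(a,8)$. If $e^3T\ge2\log x$, we pass to the disk about $e^3T$ and stop. Otherwise we pass to the disk about $e^{-3}T<\frac1{200}\log x$ and repeat; the new value of $T$ lies in $[T^2,x^{1/100}]$. The total derivative is at most $x^{1/20}$. The last disk contains a disk of radius $1/2$ which $f$ maps into $\{\re z<-cx^2\}$. This proves the claim, with $D(\xi_n,9)$ in place of $D(\xi_n,\eps_0/4)$ when $T_n\ge T_*$.

Now apply Lemma \ref{capture}(a) with $d=\min\{d_n,c\}$, $r=x^{-1/10}$, and $\ell=\eps_0/2$ or $\ell=10$. It gives a disk of hyperbolic parameters near $\kappa_0$ whose radius is at least $cx^{-1/10}$ times its distance from $\kappa_0$. The period lies in $[n,n+1+\log x]$, so at least $cx^{0.99}/\log x$ of these disks are disjoint. Each contributes at least $cx^{-3/10}$ to the integral \eqref{marc}. As $x\to\infty$ we get a contradiction.
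\end{proof}

\section{Almost indifferent cycles are rare}\label{s5}

The aim of this section is the following closing property.

\begin{proposition}\label{closing}
For every regular parameter there is $\eta>0$ such that if $h$ is a branch of $f^{-p}$, $p\ge1$, on a disk $D(x,r)$ and $|h(x)-x|\le\eta r$, then $|h'(x)|\le1-\eta$.
\end{proposition}

We argue with sequences, suppress their index, and pass to subsequences freely. We write ``$h\to\id$ on $D(x,r)$'' if this holds locally uniformly after the disk is rescaled to the unit disk. The map $f$ may vary along the sequence in Lemmas \ref{crowd}--\ref{mult}.

\subsection{Iterates close to the identity}

\begin{lemma}\label{crowd}
Fix $m\ge1$. For $1\le j\le p$, let $h_j$ be a branch of $f^{-mp}$, and let $D(x_j,r_j)$ be the largest disk about $x_j$ on which it is defined. Suppose that $h_j\to\id$ on these disks, uniformly in $j$. Let $Q_j\ni x_j$ be the dyadic square with side in $(r_j/4,r_j/2]$. Then the largest number of indices sharing the same square tends to infinity.
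\end{lemma}

\begin{proof}
Suppose that this number is bounded. Fix a large $s$. For a dyadic square $Q$, let $n(Q)$ be the number of its subsquares $s$ generations down which meet $P=P_{mp-1}$. If $n_\nu$ squares of generation $\nu$ meet $P$, then
$$\sum_Q(n(Q)-1)^+=\sum_\nu(n_{\nu+s}-n_\nu)\le smp.$$
So for some $j$ the set $P\cap D(x_j,3r_j)$ is covered by $Cs$ squares of side at most $2^{-s}r_j$. There are then a circle about $x_j$ with radius in $(\frac32r_j,2r_j)$, and a radial segment joining it to $\overline{D(x_j,r_j/2)}$, both at distance at least $2^{-s}r_j$ from $P$.

Continue $h_j$ along them. By normality of univalent maps, the continuation stays close to the identity. So $f^{mp}\to\id$ near the circle, and inside it by the maximum principle. This contradicts the maximality of $r_j$.
\end{proof}

\begin{lemma}\label{loop}
Let $0<l<p$. Suppose that $f^l\to\id$ and $f^p\to\id$ on $D(y,r)$, and that $f^l(y)\ne y$. Assume that either $f^p(y)=y$, or else $l=o(p)$ and $|f^p(y)-y|\le C|f^l(y)-y|$. Then some Jordan curve $\Gamma$ surrounds exactly one fixed point $w$ of $f^l$, and its multiplier is $1+\tau$ with $\tau\to0$ and $\re\tau=o(|\tau|)$.

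If $f^p(y)=y$, then $\Gamma\subset\bigcup_j[f^j(y),f^{j+l}(y)]$ and $f^p(w)=w$.
\end{lemma}

\begin{proof}
Let $X=f^l-\id$, and let $y'$ be the preimage of $y$ under $f^p$ near $y$. Put $y_j=f^j(y+\frac jp(y'-y))$ for $0\le j\le p$. Then $y_p=y_0$, and we take indices modulo $p$. The maps $f^j$, $j\le p$, are univalent on $D(y,r/2)$ and commute with $f^l$ and $f^p$. Moreover $\frac lp|y'-y|=o(|X(y)|)$. By Koebe's theorem, uniformly in $j$,
$$y_{j+l}-y_j=X(y_j)(1+o(1)),\qquad X'=o(1)\ \text{ on }D(y_j,10|X(y_j)|).$$
So the closed polygon $y_0,y_l,y_{2l},\dots$ is everywhere almost tangent to the vector field $X$. Following it until it first meets itself, we get a Jordan curve $\Gamma$ with the same property. By the theorem of turning tangents, $X$ has exactly one zero $w$ inside $\Gamma$. By the maximum principle, $\tau=X'(w)\to0$. Finally $\pm2\pi i/\tau=\int_\Gamma dz/X$ has argument $o(1)$.

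Suppose that $f^p(y)=y$. Then $|f^p-\id|=o(|X|)$ on $\Gamma$. So $f^p(\Gamma)$ and $\Gamma$ have the same winding number about each zero of $X$. The point $f^p(w)$ is such a zero, and $f^p(\Gamma)$ winds around it. Hence $f^p(w)=w$.
\end{proof}

\subsection{Multipliers}

From now on in this section, $m=40!$. Let $Y$ be a cycle, or a union of two cycles, of period $p\ge2$, with multipliers $\mu_i$. Call a rational function $A=O(z^{-3})$ \emph{admissible} if its poles are the points of $Y$ and are double, with leading coefficient $1$ on the first cycle and $\alpha$ on the second. By \eqref{push}, $A-f_*A\in Q(Y\cup\{0\})$. Put
$$\sigma=\mu_1^m-1,\qquad\eps=\|A-f_*A\|+\sum_i\big|\log|\mu_i|\big|.$$

\begin{lemma}\label{mult}
There is no sequence with $\sigma\ne0$ and $\eps=o(\min\{1,|\sigma|\})$, where in the case of two cycles we also require $|\alpha|\to1$ and $\mu_2^m-1=\sigma(1+o(1))$.
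\end{lemma}

\begin{proof}
Suppose that there is one. Put $e=f_*|A|-|f_*A|+2|A-f_*A|$. Integrating outside small disks about the points of $Y$, we see that the integrals of $f_*|A|$ and $|A|$ differ in the limit by $2\pi\log|\mu_1|$, plus $2\pi|\alpha|\log|\mu_2|$ if there is a second cycle. So $\int e\le C\eps$.

Let $\psi$ be a local branch of $f^{-k}$ with partial branches $\phi_i$, and let $e_k=\sum_{i<k}f_*^ie$. The triangle inequality and induction on $k$ give
\begin{equation}\label{defect}
|\psi^*A|+|A-\psi^*A|-|A|\le\sum_{i<k}\phi_i^*e\le e_k,\qquad\sum_\psi|\psi^*A|\le|A|+e_k.
\end{equation}
Write $\psi^*A=(1-b)A$. The function $b$ is holomorphic away from the zeros of $A$, because $\psi(z)\in Y$ implies $z\in Y$. The left side of the first inequality is at least $(|b|-\re b)|A|$.

\emph{Step 1: $\sigma\to0$.} For $x$ in the first cycle, let $\Phi_x$ map a left end of $\C/2\pi i\mathbb Z$ onto a punctured neighbourhood of $x$, with $\Phi_x^*A=dw^2$. Continue $\Phi_x$ along each horizontal line until it meets a zero of $A$ or $\infty$. Mark the points where this happens, and those mapped to $P_{p-1}$.

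At most $12p$ horizontal trajectories issue from the zeros and from $\infty$. The maps $\Phi_x$ together cover each point at most twice. So there are at most $14p$ marked points in total, and $\sum_x\int\Phi_x^*e_p\le Cp\eps$. Choose $x$ such that $\Phi=\Phi_x$ has at most $40$ marked points and $\int\Phi^*e_p\le C\eps$.

Let $\psi$ be the branch of $f^{-p}$ fixing $x$. By Picard's theorem $\psi\circ\Phi$ does not extend to the whole cylinder. Translate $w$ so that $\{\re w<0\}$ is the largest half-cylinder on which it is defined. We may assume that the marked points converge or leave every compact set, and that $\mu_1\to e^{i\beta}$.

On the half-cylinder, $b$ has mean zero on each vertical circle. So $\int|b|\to0$ there by \eqref{defect}, and
$$\psi(\Phi(w))=\Phi(w-i\beta+o(1))\quad\text{locally uniformly.}$$
On any fixed disk to which $\Phi$ and $\psi\circ\Phi$ continue, \eqref{defect} shows that the functions $b$ form a normal family whose limits take values in $[0,1]$. The limits are therefore constant. So $b\to0$ along every such continuation.

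Call a point $w$ of the circle $\re w=0$ \emph{flat} if $\Phi$ extends to a fixed disk about $w$ for all late terms of the sequence. At most $40$ points are not flat. Let $w$ be flat, and continue $\psi\circ\Phi$ around a small circle about $w$. It returns to itself, since two different branches with $b\to0$ would violate the second inequality in \eqref{defect}. By the argument principle, the successive logarithms which define it extend inside the circle. So $\psi\circ\Phi$ extends to a fixed disk about $w$, with $b\to0$. This provides an extension of $\Phi$ near $w-i\beta$, so that point is flat too.

Not all points are flat, by the maximality of the half-cylinder. So rotation by $\beta$ preserves a non-empty set of at most $40$ points. Hence $\sigma\to0$.

\emph{Step 2: rescaling.} Let $g=f^{mp}$. For $x\in Y$, let $\psi_x$ be the branch of $g^{-1}$ fixing $x$, and $D(x,r_x)$ its largest disk. Let $s_0$ be the minimum over $x\in Y$ of the three numbers $r_x$, $\dist(x,Y\setminus\{x\})$ and $1/|\Res_xA|$. Suppose that it is attained at $x_0$, and write $\psi=\psi_{x_0}$.

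We use the coordinate $(z-x_0)/s$, where $s\le s_0$ is maximal such that the Laurent coefficients of orders $0$ and $1$ of the rescaled differential at the origin have modulus at most one. The poles are now $1$-separated and have bounded principal parts. So the partial fraction series of $A''$ has uniformly small tails on compact sets. Hence $A\to A_\infty$, a meromorphic function on $\C$, which is rational if it has finitely many poles. Let $\alpha_0$ be its leading coefficient at the origin, and let $R=\lim r_{x_0}/s\in[1,\infty]$. By the choice of $s$,
\begin{equation}\label{nontriv}
R<\infty\quad\text{or}\quad A_\infty\ne\alpha_0/z^2.
\end{equation}

Let $B$ be a fixed disk about the origin of radius less than $R/2$. We show that its images $\phi_i(B)$ under the partial branches of $\psi$ have bounded overlap. If $\phi_i(B)$ meets $\phi_{i+l}(B)$, then $\phi_l(B)$ meets $B$. In that case $|\phi_l'(0)|$ is bounded, for otherwise $f^l$ would contract $B$ strongly into a slightly larger disk mapped into itself, whereas $|\mu_i|\to1$. So $\phi_l(0)$ is one of boundedly many points of $Y$, and there are boundedly many such $l$.

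It follows from \eqref{defect} that $\int_B(|b|-\re b)|A|\le C\eps$, for $\psi$ and for each of its partial branches. In each case $b(0)=0$. Using the mean value property along chains of disks, we get
\begin{equation}\label{binv}
b=O(\eps)\quad\text{locally uniformly in $B$, away from the zeros of }A_\infty.
\end{equation}
In the flat coordinate $\int\sqrt{A/\alpha_0}$, the map $\psi$ is therefore translation by $-\sigma(1+o(1))$. With the maximum principle this gives
$$(\psi-\id)/\sigma\to X\quad\text{on }D(0,R/2),\qquad A_\infty X^2=\alpha_0,$$
where $X$ is holomorphic. In particular $\psi\to\id$ on its largest disk.

\emph{Step 3: $R=\infty$.} If $x=\phi_i(x_0)$, then $\psi_x=\phi_i\circ\psi\circ\phi_i^{-1}$. Koebe's theorem and the symmetric relation show that $r_x\sim|\phi_i'(x_0)|r_{x_0}$, and that $\psi_x\to\id$ on $D(x,r_x)$. By Lemma \ref{crowd}, some such $x$ has another point of its cycle at distance $o(r_x)$. Applying $f^i$, we get the same for $x_0$. So $R=\infty$.

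\emph{Step 4: the contradiction.} Now $X$ is entire, and its zeros are the poles of $A_\infty$. By \eqref{binv}, $\psi$ fixes the points of $Y$ in any bounded region. So $X'=-1$ at every zero. If there were finitely many zeros, $X$ would be a polynomial. It would be linear, since otherwise the residues of $1/X$ sum to zero. This is excluded by \eqref{nontriv}.

Hence two points $y$ and $f^l(y)$, $0<l<p$, of one cycle stay in a bounded region. The partial branch $\phi_l$ sends $f^l(y)$ to $y$. Its derivative is bounded, as in Step 2. By \eqref{binv} it sends poles to poles, so it converges to a non-constant affine map which preserves $A_\infty$. Since $f^l$ commutes with $g$, this map also preserves $X$. If it were not a translation, its fixed point would be a zero of $X$, and the nearby point of $Y$ would be fixed by $f^l$. So it is a translation.

Thus Lemma \ref{loop} applies to $f^l$ and $g$ on a large disk about $y$. It gives a curve $\Gamma$ around a point $w$ fixed by both maps, and $w\notin Y$ because $l<p$. The function $F=A\cdot(g-\id)^2/\sigma^2$ is entire and vanishes at $w$. It tends to $\alpha_0$ on bounded regions of the rescaled plane. By \eqref{binv}, and since the partial branches are almost affine there, the same holds on the images of these regions under all partial branches. So $F\to\alpha_0\ne0$ on $\Gamma$, which contradicts the maximum principle.
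\end{proof}

\begin{lemma}\label{sector}
For a regular parameter there is $c>0$ such that every fixed point of every iterate has a multiplier $\mu$ with $\log|\mu|\ge c\min\{1,|\mu^m-1|\}$.
\end{lemma}

\begin{proof}
The inequality passes to powers of $\mu$, so it suffices to consider multipliers of cycles. Suppose that $s=\log|\mu|=o(\min\{1,|\sigma|\})$ along a sequence of cycles, where $\sigma=\mu^m-1$. Their periods tend to infinity, since each iterate is strongly expanding near its large fixed points \cite{EL}.

Let $Y$ be as above, with multipliers different from $1$. Let $v(x)=dx/d\kappa$ for $x\in Y$, and $v(0)=0$. Then $v(f(x))=f(x)(v(x)+1)$, which shows that $v$ is not affine on $Y\cup\{0\}$. Let $N>0$ be its norm on $Q(Y\cup\{0\})$. By \eqref{push},
$$\langle v,q-f_*q\rangle=0\quad(q\in Q(Y)),\qquad\langle v,A-f_*A\rangle=\frac{\mu_1'}{\mu_1}+\alpha\frac{\mu_2'}{\mu_2},$$
where the last term is omitted for one cycle. The map $\id-f_*$ is injective, so by dimension it sends $Q(Y)$ onto the kernel of $v$. Hence
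\begin{equation}\label{minA}
\min_A\|A-f_*A\|=\frac1N\Big|\frac{\mu_1'}{\mu_1}+\alpha\frac{\mu_2'}{\mu_2}\Big|.
\end{equation}

Let $w_0=\log\mu$. By Lemma \ref{mult} and \eqref{minA}, we have $|\mu'/\mu|\ge c|\sigma|N$ for any cycle of any exponential map with $\log\mu\in D(w_0,4s)$. Continue the inverse $\varkappa$ of $\kappa\mapsto\log\mu$ along a radius of this disk. Then $\int N\,|d\kappa|<\infty$. Extend $v$ to a field of norm at most $\pi N$ and apply \eqref{zyg}. It shows that each difference $x-y$ of distinct points of the cycle converges to a point of $\C\setminus2\pi i\mathbb Z$. Since $f(x)-f(y)=f(y)(e^{x-y}-1)$, the cycle and the parameter converge too. So $\varkappa$ is defined and locally univalent on $D(w_0,4s)$.

We claim that $s|\varkappa''/\varkappa'|$ is bounded on $D(w_0,3s)$. If not, rescale at the point where $|\varkappa''/\varkappa'|$ times the distance to $\partial D(w_0,\frac72s)$ is maximal. The limit is an entire function $G$ for which $G''/G'$ is bounded and not zero, hence a non-zero constant. So $G$ is periodic. There are then $w_1\ne w_2$ with $\varkappa(w_1)=\varkappa(w_2)$ and $\alpha:=-\varkappa'(w_2)/\varkappa'(w_1)\to-1$. This gives two cycles of one map for which \eqref{minA} vanishes, contrary to Lemma \ref{mult}.

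Thus $\varkappa$ has bounded distortion. The set $\varkappa(D(w_0-2s,s/2))$ consists of hyperbolic parameters, and contains a disk whose radius is comparable to its distance from $\kappa_0$. The radius is at most $\pi$, because $|\lambda|<1/e$ gives period one and real $\lambda>1/e$ is not hyperbolic. Disks of different periods are disjoint, so the radii tend to zero. Hence $\kappa_0$ is not a density point of $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closing}]
By Lemma \ref{sector}, multipliers $1+\tau$ close to $1$ satisfy
\begin{equation}\label{cone}
\re\tau\ge c|\tau|.
\end{equation}
Consider branches $h$ on $D(x,r)$ with $h(x)-x=o(r)$. As there is no attracting cycle, $|h'(x)|\le1+o(1)$.

\emph{If $h'(x)\to1$, then $h\to\id$.} Otherwise the rescaled limit has an isolated multiple fixed point. The sum of $1/\tau$ over the fixed points converging to it is then bounded, by the residue theorem. By \eqref{cone} its real part tends to infinity.

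\emph{No sequence of branches tends to the identity.} Otherwise let $\vartheta\to0$, and let $p$ be minimal such that some branch $h$ of $f^{-p}$ satisfies $|h-\id|\le\vartheta r$ on some disk $D(x,r)$. Let $\phi_j$ be its partial branches, $x_j=\phi_j(x)$, and $h_j=\phi_j\circ h\circ\phi_j^{-1}$ for $0\le j<p$. Then $|h_j-\id|\le C\vartheta r_j'$ on some disk $D(x_j,r_j')$. By the previous paragraph, $h_j\to\id$ on its largest disk $D(x_j,r_j)$, and we may assume $r_j'\le r_j/2$.

By Lemma \ref{crowd} and the pigeonhole principle, there are $j<j+l<p$ with $l=o(p)$, $x_{j+l}-x_j=o(r_j)$ and $\arg(\phi_{j+l}'(x)/\phi_j'(x))\to0$. The branch $\phi=f^{p-l}\circ h_j$ sends $x_j$ to $x_{j+l}$. We have $|\phi'(x_j)|\ge1-o(1)$, since otherwise $f^{p-l}=\phi\circ h_j^{-1}$ would have an attracting fixed point. So $\phi'(x_j)\to1$, and $\phi\to\id$ on $D(x_j,r_j)$. By the minimality of $p$, some $y\in D(x_j,r_j')$ satisfies $|\phi(y)-y|>\vartheta r_j'\ge c|h_j(y)-y|$. Now Lemma \ref{loop} contradicts \eqref{cone}.

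Finally, if the proposition failed, there would be branches with $h(x)-x=o(r)$ and $|h'(x)|\to1$. If $h'(x)$ does not tend to $1$, then $h$ has a fixed point near $x$, and Lemma \ref{sector} gives $h'(x)^m\to1$. In either case $h^m\to\id$ on a smaller disk, which we have excluded.
\end{proof}

\section{Bounded geometry is rare}\label{s6}

Fix a regular parameter. By Proposition \ref{prop4}, \eqref{radii} and \eqref{nonhyp},
\begin{equation}\label{bg}
u_n\sim d_n\sim d_{n+1},\qquad\theta_n\sim|\Delta_n|d_n\le C.
\end{equation}
In particular $d_n\to0$, and the points $\xi_j$ are distinct. For $a=\xi_j\in P_n$, put $\sigma_n(a)=|\Delta_j|d_n$. This is the size of $f^j(D(0,cd_n))$. Let $\delta_n(x)=\dist(x,P_n)$. Let $\rho_n$ be the hyperbolic density of $\X_n=\C\setminus P_n$. This surface has area $2\pi n$, and $f^*\rho_{n+1}\ge\rho_n$.

\subsection{Geometry of the singular orbit}

\begin{lemma}\label{sep}
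Distinct points $a,b\in P_n$ satisfy $|a-b|\ge c\sigma_n(a)$. No point of $D(0,cd_n)$ returns to this disk within $n$ steps, and $d_{2n}\ge cd_n$.
\end{lemma}

\begin{proof}
Suppose that $i<j\le n$ and $|\xi_i-\xi_j|\le\eps d_n\max\{|\Delta_i|,|\Delta_j|\}$, with $\eps$ small. Then $|\Delta_i|\le C|\Delta_j|$, or else $f^{j-i}$ would have an attracting fixed point. Apply Proposition \ref{closing} to $f^i\circ\psi_j$ on $D(\xi_j,c|\Delta_j|d_n)$. It shows that this branch has a fixed point $w$ within $C\eps|\Delta_j|d_n$ of $\xi_j$.

The point $y=\psi_j(w)$ is preperiodic, with $0<|y|\le C\eps d_n$. Its orbit is contained in $\{y,\dots,f^j(y)\}$, so $|f^k(y)|\ge d_n/2$ for all $k\ge1$ by Koebe's theorem. Let $n'$ be maximal with $u_{n'}\ge10|y|$. Koebe's theorem gives $d_{n'}\ge cd_n$. But $u_{n'+1}<C\eps d_n$, contrary to \eqref{bg}.

It follows that the sets $f^j(D(0,cd_n))$, $0\le j\le n$, are disjoint. So at most one $j\in(n,2n]$ has $|\xi_j|<cd_n$, and \eqref{bg} gives the last claim.
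\end{proof}

Fix $c_0$ such that $|a-b|\ge4c_0\sigma_n(a)$ in this lemma.

\begin{lemma}\label{perfect}
If $a\in P_n$ and $c_0\sigma_n(a)\le s\le\diam P_n$, then $|a-b|\sim s$ for some $b\in P_n$. Consequently, if $\delta_n(x)=|x-a|\ge c\sigma_n(a)$, then
\begin{equation}\label{dens}
\rho_n(x)\,\delta_n(x)\ge\frac{c}{1+\log^+(\delta_n(x)/\diam P_n)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\{s/A\le|z-a|\le As\}$ misses $P_n$, with $A$ large. This annulus separates $P_n$. Each $\xi_j$ lies within $\theta_j\le C$ of an earlier point, so $As\le C$. Let $\xi_i$ be the first point in the inner disk. Then $|\Delta_i|d_{\max\{i,1\}}\ge cAs$ by \eqref{bg}, and $|\Delta_i|d_n\le Cs$ by Lemma \ref{sep}. Choose $k$ with $|\xi_k|=d_k\sim\sqrt A\,s/|\Delta_i|$. Then $i\le k\le n/2$, and $\xi_{i+k}$ lies in the annulus. This is a contradiction.

For \eqref{dens}, compare $\X_n$ with $\C\setminus\{a,b\}$.
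\end{proof}

\begin{lemma}\label{comb}
Let $m\le n$. For every $b\in P_n$ there is $a\in P_m$ with
\begin{equation}\label{parent}
|a-b|+\sigma_m(a)\le C(n/m)^C\sigma_n(b).
\end{equation}
Moreover $d_n\le C(m/n)^cd_m$ and $\diam P_n\le\diam P_m+C\log(2n/m)$.
\end{lemma}

\begin{proof}
Let $n<N$ with $d_N\ge cd_n$. Let $j\in(n,N]$ minimize $\tau=|\Delta_j|d_n/\delta_n(\xi_j)$. We claim that if $\tau$ is sufficiently small, then there is $k$ with
\begin{equation}\label{visit}
n<k<N-n,\qquad|\xi_k|\le Cd_n,\qquad|\Delta_k|\ge c.
\end{equation}
Indeed, $\theta_j\le C\tau\delta_n(\xi_j)$. So any $l<j$ with $|\xi_l-\xi_j|\le\theta_j/\eta$ satisfies $l>n$. By minimality it also satisfies $|\Delta_l|>(1-\eta)|\Delta_j|$. Take $i<j$ with $|\xi_i-\xi_j|=\theta_j$. By Proposition \ref{closing}, the branch of $f^{i-j}$ sending $\xi_j$ to $\xi_i$ does not extend to $D(\xi_j,\theta_j/\eta)$. Lemma \ref{obst} provides an index $l<j-i$ with $\xi_l$ in this disk. We have $|\Delta_l|\sim|\Delta_j|$ by Lemma \ref{sep}, so $\Lambda\le C$. Then $k=j-l$ satisfies \eqref{visit}.

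For $N=2n$ there is no such $k$. So $\delta_n(b)\le C\sigma_{2n}(b)\le C$ for all $b\in P_{2n}$. With Lemma \ref{sep} and iteration, this gives \eqref{parent} and the bound on the diameter.

Now let $d_N\ge d_n/2$. By Lemma \ref{sep}, boundedly many $k\le N$ satisfy the last two inequalities in \eqref{visit}. They cut $(n,N]$ into boundedly many intervals $(n',N']$, on each of which $\sigma_N(\xi_j)\ge c\delta_{n'}(\xi_j)$. The disks $D(\xi_j,c\delta_{n'}(\xi_j))$, $n'<j\le N'$, are then disjoint. By \eqref{dens} each has definite area in $\X_{n'}$. So $N'\le Cn'$, and therefore $N\le Cn$. This proves the decay of $d_n$.
\end{proof}

\subsection{Contraction}

\begin{proposition}\label{contraction}
There are $\gamma<1$ and a power of two $K$ such that $\|f_*^{Kn}q\|\le\gamma\|q\|$ for all large powers of two $n$ and all $q\in Q(P_n)$.
\end{proposition}

The reason is as follows. Near $0$ a differential has at most a simple pole, so its mass decays exponentially in the logarithmic depth. The proportion of points which reach a given depth decays much more slowly.

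Let $C_1$ be a large constant, let $t$ be much larger, and let $K\sim e^{C_1t}$. Put $N=Kn$ and $\mathcal D=D(0,e^{-t}d_{2N})$. Let $G$ be the open set of points which enter $\mathcal D$ within $N$ steps. A \emph{hole} is a disk mapped into $\mathcal D$ by some $f^k$ with $k\le N-n$.

\begin{lemma}\label{hole}
Let $m\le2n$, $b\in P_m$ and $e^{-t}\sigma_m(b)\le r\le c_0\sigma_m(b)$. Then $D(b,r)\setminus\{b\}$ contains a hole of radius $s^{-C}r$, where $s=t+\log(2n/m)$.
\end{lemma}

\begin{proof}
For any $k'$, the singular orbit visits $D(0,cd_{k'})$ only boundedly often up to time $Ck'$. Meanwhile $d_k$ drops by a large factor, by Lemma \ref{comb}. So there is $k\sim k'$ such that $\xi_k$ has depth $\sim1$ in $H_k$. Then $|\Delta_k|d_k\sim1$ by \eqref{bg}.

The disk of radius one centred at $\xi_k-Cs$ is mapped by $f$ into $\mathcal D$. By Koebe's theorem on $H_k$, its image under $\psi_k$ lies in $D(0,s^Cd_k)\setminus\{0\}$ and contains a disk of radius $s^{-C}d_k$. Choose $k$ with $s^Cd_k$ comparable to a small multiple of $rd_m/\sigma_m(b)$. By Lemma \ref{comb}, $k\le Cm(e^ts^C)^C<N-n$ if $C_1$ and $t$ are large. If $b=\xi_i$, apply $f^i$.
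\end{proof}

For $x\in\X_n$, let $\pi_x:\mathbb D\to\X_n$ be a universal covering with $\pi_x(0)=x$. Let $B_R$ be the hyperbolic disk of radius $R$ about $0$.

\begin{lemma}\label{see}
There is $R\le C\log\log t$ with the following property, for all large $n$. Suppose that $x\notin G$ lies outside the horodisks of boundary length $1/2$ in $\X_n$, and that its orbit misses the singular orbit. Then $\widetilde G=\pi_x^{-1}(G)\cap B_R$ satisfies
$$\int_{\widetilde G}\frac{\dist(y,\partial\widetilde G)}{|y|^3}\ge t^{-C}.$$
\end{lemma}

\begin{proof}
Let $x_j=f^j(x)$ for $0\le j\le n$. The inverse branch sending $x_j$ to $x$ continues along all paths in $\X_{2n}$. It takes values in $\X_n$ and does not increase hyperbolic length. We lift it to $\mathbb D$. In the first three cases below we find in $\widetilde G$ a single disk whose radius is at least $t^{-C}$ times its distance from $0$, which is enough. Let $b$ be a point of $P_{2n}$ nearest to $x_j$, and let $A=(\log t)^{C_2}$, with $C_2$ to be chosen.

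\emph{Case 1: $|x_j|\ge3\diam P_{2n}$ for some $j$.} Since $\diam P_{2n}\ge\log(1/d_{2n})-C$, the disk $D(-|x_j|,|x_j|/10)$ is a hole for large $n$. Pull it back along the circle $|z|=|x_j|$.

\emph{Case 2: $e^{-t}\sigma_{2n}(b)\le|x_j-b|\le A\sigma_{2n}(b)$ for some $j$.} Take the hole of Lemma \ref{hole} with $r=\min\{|x_j-b|,c_0\sigma_{2n}(b)\}$. Join $x_j$ to its centre by moving straight towards $b$ and then around $b$. This path has quasihyperbolic length at most $C\log t$ and hyperbolic length at most $C\log\log t$. Pull back along it and use Koebe's theorem.

\emph{Case 3: $|x_j-b|<e^{-t}\sigma_{2n}(b)$ for some $j$.} Suppose that the branch extends to $D(b,2c_0\sigma_{2n}(b))$. It cannot send $b$ to $P_n$, since $x$ would then lie on a loop of length $C/t$ around a puncture. So it maps this disk into $\X_n$, and we pull back the hole of Lemma \ref{hole}.

If it does not extend, a partial branch of some length $i<j$ sends $b$ to $0$. Then $|x_{j-i}|\le Ce^{-t}d_{2n}$, so $x_{j-i-1}$ has depth at least $t/2$ in $H_{2n+1}\subset\X_{2n}$. This half-plane contains a hole of radius $t$ at distance $Ct$ from $x_{j-i-1}$, and we pull it back.

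\emph{Case 4: none of the above.} Here we shall find many small disks. Fix a small $\eps>0$. Call a power of two $m\le2n$ a \emph{level} of $x_j$ if
$$m=1,\quad\text{or}\quad\delta_m(x_j)\le2^{-\eps}\delta_{m/2}(x_j),\quad\text{or}\quad|x_j-a|\le c_0\sigma_m(a)\text{ for some }a\in P_m.$$
Let $m(j)$ be the largest level of $x_j$. We always write $g=2n/m$.

If $m$ is a level of $x_j$, $m\le T\le2n$, and $b\in P_T$ is nearest to $x_j$, then
\begin{equation}\label{near}
\delta_T(x_j)\le C_\eps(T/m)^C\log(2g)\,\sigma_T(b).
\end{equation}
This follows from \eqref{parent} in each of the three cases. In the first, $\sigma_T(b)\ge cT^{-C}$ and $|x_j|\le C\log(2g)$. In the second, $\delta_{m/2}(b)\ge(2^\eps-1)\delta_T(x_j)$. In the third, either $b=a$ or $\delta_m(b)=|a-b|\ge c\sigma_T(a)$.

Take $T=2n$ in \eqref{near}. As we are not in Case 2 or 3, we can choose $C_2$ so that $g^\eps\ge\log t$ for every level of every $x_j$.

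If $m(j)\le m$, with $g^\eps\ge\log t$, then $\delta_{2m}(x_j)\le g^\eps\delta_{2n}(x_j)$. Also $|x_j|\le3\diam P_{2m}+C\log g$. So \eqref{dens} gives
\begin{equation}\label{far}
\rho_{2m}(x_j)\,\delta_{2n}(x_j)\ge g^{-2\eps}.
\end{equation}

For each $m$ choose a power of two $T\sim mg^{10\eps}$. An \emph{$m$-block} is an interval $[j-T,j]$ such that $m(j)=m$ and $m(i)\le m$ for all $i$ in it. Start at $j=n$. If the interval belonging to $m(j)$ is not a block, move to a time in it with a larger level, and repeat. We find a block after moving back by at most $C$ times its length. Continue from its left end, until the time $n/2$ is passed. This produces blocks with disjoint interiors and $\sum g^{10\eps-1}\ge c$. All the $g$ are large powers of two. So for some $m$ there are at least $g^{1/2}$ such $m$-blocks. Fix this $m$.

The numbers $E_i=|Df^i(x)|\rho_{n+i}(x_i)/\rho_n(x)$ are non-decreasing. Let $\eta'$ be much smaller than $\eta$. Within an $m$-block, the disks $D(x_i,\eta'\delta_{2n}(x_i))$ have area at least $cg^{-4\eps}$ in $\X_{2m}$, by \eqref{far}. So among any $Cmg^{4\eps}$ consecutive ones, two meet. Between two such times, $E$ grows by a factor at least $1+\eta/2$, by Proposition \ref{closing}. Therefore
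\begin{equation}\label{grow}
E_j\ge\exp(cg^{6\eps})\,E_{j-T}\quad\text{for every $m$-block }[j-T,j].
\end{equation}

Let $b\in P_T$ be nearest to $x_j$, and take the hole in $D(b,c_0\sigma_T(b))$ given by Lemma \ref{hole}. Since $T$ is not a level, $x_j$ lies outside this disk. By \eqref{near}, we can join $x_j$ to the hole by a path in $\X_T$ of quasihyperbolic length at most $C\log(g^\eps t)$. Pull back along it by $T$ steps. With $\Lambda=(g^\eps t)^C$ and $w=\delta_{2n}(x_j)/|Df^T(x_{j-T})|$, we obtain a disk of radius $w/\Lambda$ within distance $\Lambda w$ of $x_{j-T}$. The exponent $C$ does not depend on $\eps$.

The factor in \eqref{grow} exceeds any fixed power of $\Lambda$ when $t$ is large. So by \eqref{far} this disk lies in $D(x_{j-T},\delta_{2n}(x_{j-T})/4)$, and we can pull it back to $\mathbb D$. We get a disk in $\widetilde G$ of radius $\Lambda^{-2}/E_j$ within distance $\Lambda^2/E_j$ of $0$. It does not contain $0$. By \eqref{grow}, the concentric disks of half the radius are disjoint for different blocks. Together they contribute at least $cg^{1/2}\Lambda^{-12}$ to the integral. This is at least $t^{-C}$ if $\eps$ was chosen small enough.
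\end{proof}

\begin{proof}[Proof of Proposition \ref{contraction}]
Let $\|q\|=1$ and $q_j=f_*^jq$. For $j\le N$, the function $zq_j$ is holomorphic in $D(0,d_{2N})$. With $D'=D(0,cd_{2N})$ we get
$$\int_{\mathcal D}|q_j|\le Ce^{-t}\int_{D'}|q_j|\le Ce^{-t}\int_{f^{-j}(D')}|q|.$$
The sets $f^{-j}(D')$, $j\le N$, are disjoint by Lemma \ref{sep}. Since $|q_{j+1}|\le f_*|q_j|$, it follows that
\begin{equation}\label{loss}
\|q_N\|\le\int_{\C\setminus G}|q|+\sum_{j\le N}\int_{\mathcal D}|q_j|\le1-\int_G|q|+Ce^{-t}.
\end{equation}

It remains to bound $\int_G|q|$ from below. Let $x$ lie outside the horodisks of boundary length one. Integrate Lemma \ref{see} over a fixed small disk about $x$. By Fubini's theorem, $\pi_x^{-1}(G)\cap B_{R+1}$ has area at least $t^{-C}$.

Let $F_x=\pi_x^*q$ and $\varphi=|q|/\rho_n^2$, so that $|F_x(0)|=4\varphi(x)$. Write $|B_R|$ for hyperbolic area. For measurable $E\subset\X_n$, the invariance of hyperbolic area gives
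\begin{equation}\label{unfold}
\int_{\X_n}\Big(\int_{B_R\cap\pi_x^{-1}(E)}|F_x|\Big)\rho_n(x)^2=|B_R|\int_E|q|.
\end{equation}
The horodisks of length one carry less than half of the mass of $|q|$, since the poles are simple. By \eqref{unfold} and Markov's inequality, the points $x$ outside them with $\int_{B_{R+3}}|F_x|\le4|B_{R+3}|\varphi(x)$ carry mass at least $1/4$.

For such $x$ we have $|F_x|\le e^{CR}|F_x(0)|$ on $B_{R+2}$. By Cartan's minimum modulus estimate, $|F_x|\ge\exp(-e^{CR}\log t)|F_x(0)|$ on at least half of $\pi_x^{-1}(G)\cap B_{R+1}$. Using \eqref{unfold} again, together with $R\le C\log\log t$, we obtain
$$\int_G|q|\ge\exp\big(-(\log t)^C\big).$$
For large $t$ this exceeds twice the term $Ce^{-t}$ in \eqref{loss}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $\kappa\in\C$ and $n\ge2$, let $r_n(\kappa)$ be the distance from $\kappa$ to the set of parameters at which two of $\xi_0,\dots,\xi_n$ coincide. At a regular parameter $r_n>0$, and $P_n$ moves holomorphically over $D(\kappa,r_n)$. By S{\l}odkowski's theorem \cite{Sl}, the motion extends to the whole plane.

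\begin{lemma}\label{last}
At a regular parameter, $r_n\le Cn^{-c}$ and $r_{3n}\ge cr_{2n}$.
\end{lemma}

\begin{proof}
Let $v(\xi_j)=\xi_j'(\kappa)$, and let $N_n$ be the norm of $v$ on $Q(P_n)$. This sequence is non-decreasing. We have $N_2>0$, because $\xi_2/\xi_1=e^\lambda$ has non-zero derivative. By \eqref{push}, $\langle v,f_*q\rangle=\langle v,q\rangle$. So Proposition \ref{contraction} gives $N_{2Kn}\ge N_n/\gamma$, and hence $N_n\ge cn^c$. On the other hand, the derivative of the extended motion is a quasiconformal vector field of norm at most $1/r_n$. So $N_n\le C/r_n$, which proves the first claim.

For the second, let $|\kappa'-\kappa|<\eps r_{2n}$. The motion gives a $(1+C\eps)$-quasiconformal map $h$ with $h(\xi_j)=\xi_j(\kappa')$ for $j\le2n$. Lifting the motion $n$ times, we get $\tilde h$ with the same dilatation, such that $f_{\kappa'}^n\circ\tilde h=h\circ f^n$ and $\tilde h=h$ on $P_n$.

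Let $n<j\le2n$. By Lemmas \ref{sep}--\ref{comb}, there are two points of $P_n$ within $C\sigma_{2n}(\xi_j)$ of $\xi_j$ and at least $c\sigma_{2n}(\xi_j)$ apart. The map $\tilde h^{-1}\circ h$ fixes them. So it moves $\xi_j$ by $o(\sigma_{2n}(\xi_j))$ as $\eps\to0$, uniformly in $n$. By Koebe's theorem,
$$h^{-1}(\xi_{j+n}(\kappa'))=f^n(\tilde h^{-1}(h(\xi_j)))=\xi_{j+n}+o(\sigma_{3n}(\xi_{j+n})).$$
By Lemma \ref{sep}, the points $\xi_0(\kappa'),\dots,\xi_{3n}(\kappa')$ are distinct when $\eps$ is small.
\end{proof}

Now let $n\ge4$ run through the powers of two. For $k\ge2$, let $\mathcal E_k$ be the set of parameters for which $0<r_n\to0$ and
$$r_{2n}\ge r_n/k\ \text{ for all }n,\qquad r_{2n}\le(1-1/k)r_n\ \text{ for infinitely many }n.$$
By Lemma \ref{last}, every regular parameter belongs to some $\mathcal E_k$.

Let $\kappa\in\mathcal E_k$, take $n$ for which the second inequality holds, and put $r=r_n(\kappa)$. There is $\kappa_1$ with $r_{2n}(\kappa_1)=0$ and $|\kappa_1-\kappa|\le(1-1/k)r$. Then $r_n(\kappa_1)\ge r/k$. On the disk $D(\kappa_1,r/3k^2)$ we have $r_{2n}<r/3k^2$ and $r_n>2r/3k$. So this disk is disjoint from $\mathcal E_k$, and it lies in $D(\kappa,r)$.

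Since $r$ can be taken arbitrarily small, $\mathcal E_k$ is porous at each of its points. By the Lebesgue density theorem, $\meas\mathcal E_k=0$. Hence the regular parameters form a null set. Almost every non-hyperbolic parameter is regular, so $\meas\mathcal N=0$. This proves Theorem \ref{main}.\qed

\end{document}
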